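\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title{Distribution of the rapidities and relaxation in the Lieb--Liniger gas with the condensate initial condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the repulsive Lieb--Liniger gas on a ring when all particles start with zero momentum. For every coupling and density we prove that the empirical distribution of the rapidities, and the long time average of the pair correlation, converge in the thermodynamic limit to the values predicted by De Nardis, Wouters, Brockmann and Caux. For all couplings outside a countable set we also prove relaxation: the pair correlation is close to its limit at most times. The starting point is the continuum form of the symmetrization identity which Lee found for the ASEP with the alternating initial condition.
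\end{abstract}

\section{Introduction}
The Lieb--Liniger gas is a system of $N$ bosons on the ring $\mathbb R/L\mathbb Z$ which repel each other on contact. Its Hamiltonian is
\[
H=-\sum_{j}\frac{\partial^2}{\partial x_j^2}+2c\sum_{j<k}\delta(x_j-x_k),\qquad c>0 .
\]
Lieb and Liniger \cite{LL} diagonalized $H$ by the \textit{Bethe Ansatz}. Each eigenfunction is labeled by $N$ real numbers, called \textit{rapidities}. Since these are conserved, a gas prepared out of equilibrium is not expected to become thermal. It is expected to relax to a stationary state determined by the distribution of the rapidities \cite{RDYO}. Relaxation of this kind has been proved for large classes of free systems \cite{CDEO,GEF}, and exact results exist for the cellular automaton Rule 54 \cite{KBP}.

The standard test case for the interacting gas is the \textit{condensate initial condition}, in which the wave function at $t=0$ is constant. Kormos, Shashi, Chou, Caux and Imambekov \cite{KSCCI} studied it through the conserved charges of a lattice approximation. Kormos, Collura and Calabrese \cite{KCC} solved the case $c=\infty$, where the gas reduces to free fermions. For finite $c$, De Nardis, Wouters, Brockmann and Caux \cite{DWBC} conjectured a formula for the overlap of the condensate with an eigenfunction, and Brockmann \cite{Br} proved it. The authors of \cite{DWBC} then used the \textit{quench action} method of Caux and Essler \cite{CE}, which replaces the sum over eigenfunctions by a functional integral and keeps only the saddle point. This led them to predict the density of the rapidities and the stationary pair correlation. Numerical tests with a few particles are given in \cite{Zill}. In thermal equilibrium the corresponding saddle point argument of Yang and Yang \cite{YY} was made rigorous by Dorlas, Lewis and Pul\'e \cite{DLP}. For the condensate we know of no proof of the predictions, and of no proof that the gas relaxes when $c<\infty$.

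A similar initial state occurs in the asymmetric simple exclusion process (ASEP). Lee \cite{Lee} summed the Bethe Ansatz formula over the alternating initial condition and obtained nested geometric series. He showed that their symmetrization is a product, using induction and a residue calculation in which a reflection pairs the poles. Calabrese and Le Doussal \cite{CLD1} stated the continuum counterpart of this identity for the KPZ equation and related it to the condensate in \cite{CLD2}. See also Ortmann, Quastel and Remenik \cite{OQR}.

Here we start from Lee's method and prove the two predictions of \cite{DWBC}, with the time average taken before the thermodynamic limit. We fix $c>0$ and a density $n>0$, take $N=2M$ even, and put $L=N/n$. Let $\Psi_0=L^{-N/2}$ and $\Psi_t=e^{-itH}\Psi_0$. The pair correlation is
\[
g_2(t)=\frac{2}{n^2L}\sum_{j<k}\langle\Psi_t,\delta(x_j-x_k)\Psi_t\rangle ,
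\]
and a bar denotes the time average $\lim_{T\to\infty}T^{-1}\int_0^T dt$. We show that the rapidities have the limiting density
\begin{equation}\label{rho}
\rho(\lambda)=\frac{\sqrt y}{2\pi}\re\frac{\mathsf I_{b}(2\sqrt y)}{\mathsf I_{b-1}(2\sqrt y)},\qquad y=\frac{4n}{c},\quad b=-\frac{2i\lambda}{c},
\end{equation}
where $\mathsf I_b$ is the modified Bessel function, and that $\overline{g_2}$ converges to the constant $g_2^*$ in (\ref{gstar}). If $c/n$ lies outside a countable set, then moreover
\[
\lim_{N\to\infty}\overline{|g_2-g_2^*|^2}=0 .
\]

Section 2 collects the facts on the eigenfunctions that we need. In Section 3.1 we derive the known overlap formula by Lee's method. The new ingredients are a comparison of the overlaps with independent Bernoulli variables (Lemma \ref{dom}) and the rational independence of the energies, which comes from the transcendence of $\pi$ (Lemma \ref{indep}). The final results are Theorems \ref{T1}, \ref{T2} and \ref{T3}.

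\section{Known results on the eigenfunctions}
The operator $H$ acts on symmetric functions in $L^2((\mathbb R/L\mathbb Z)^N)$. It is defined by the quadratic form
\[
\mathcal E(\Phi)=\|\nabla\Phi\|^2+c\,q(\Phi),\qquad q(\Phi)=2\sum_{j<k}\int_{x_j=x_k}|\Phi|^2
\]
on the Sobolev space $H^1$, where each integral is over the $N-1$ remaining variables. Thus $g_2(t)=q(\Psi_t)/(n^2L)$, and
\begin{equation}\label{energy}
0\le cq\le\mathcal E,\qquad \mathcal E(\Psi_t)=\mathcal E(\Psi_0)\le cn^2L .
\end{equation}
Put
\[
\Theta(x)=2\arctan\frac xc,\qquad K(x)=\Theta'(x)=\frac{2c}{x^2+c^2},\qquad S(x)=\frac{x+ic}{x-ic}.
\]
For each set $I=\{I_1<\dots<I_N\}\subset\mathbb Z+\frac12$ the Bethe equations
\begin{equation}\label{bethe}
L\lambda_j+\sum_k\Theta(\lambda_j-\lambda_k)=2\pi I_j
\end{equation}
have a unique real solution, and $\lambda_1<\dots<\lambda_N$ \cite{YY}. They imply $e^{iL\lambda_j}=\prod_{k\ne j}S(\lambda_j-\lambda_k)$. Their Jacobian
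\[
G_{jk}=\delta_{jk}\Big(L+\sum_lK(\lambda_j-\lambda_l)\Big)-K(\lambda_j-\lambda_k)
\]
is $L$ plus a graph Laplacian. Hence $G\ge L$, and the $\lambda_j$ are real analytic in $c$.

Let $\chi_I$ be the symmetric function given on $0\le x_1\le\dots\le x_N\le L$ by
\begin{equation}\label{chi}
\chi_I(x)=\sum_{\sigma\in\mathbb S_N}\prod_{j<k}\Big(1-\frac{ic}{\lambda_{\sigma(k)}-\lambda_{\sigma(j)}}\Big)\prod_je^{i\lambda_{\sigma(j)}x_j}.
\end{equation}
It is an eigenfunction of $H$ with eigenvalue $E_I=\sum_j\lambda_j^2$ \cite{LL}. Dorlas \cite{Do} proved that the $\chi_I$ form an orthogonal basis, and Korepin \cite{Ko} proved Gaudin's formula
\begin{equation}\label{norm}
\|\chi_I\|^2=N!\prod_{j<k}\Big(1+\frac{c^2}{(\lambda_j-\lambda_k)^2}\Big)\det G .
\end{equation}
A measurement of the rapidities in the state $\Psi_t$, at any time, gives the outcome $I$ with probability
\[
p_I=|\langle\Psi_0,\chi_I\rangle|^2/\|\chi_I\|^2 .
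\]
We write $\mathbb P$ and $\mathbb E$ for this law and its expectation, and $\nu_I=L^{-1}\sum_j\delta_{\lambda_j}$ for the empirical measure, which has mass $n$.

By uniqueness, the rapidities are symmetric about $0$ exactly when $I=-I$. In that case we write them as $\pm\mu_1,\dots,\pm\mu_M$ with $0<\mu_1<\dots<\mu_M$. Restricting $G$ to even and to odd vectors gives $\det G=\det G^+\det G^-$, where $G^\pm\ge L$ and
\[
G^\pm_{jk}=\delta_{jk}\Big(L+\sum_{l=1}^MK^+_{jl}\Big)-K^\pm_{jk},\qquad K^\pm_{jk}=K(\mu_j-\mu_k)\pm K(\mu_j+\mu_k).
\]
Below, $C$ denotes a constant which does not depend on $N$ or $I$.

\section{Condensate initial condition on the ring}
\subsection{Symmetrization and the overlap}
To find $p_I$ we must integrate (\ref{chi}). For one plane wave with generic $k_1,\dots,k_N$, integration over the gaps between the particles gives
\begin{equation}\label{nested}
\int\limits_{0<x_1<\dots<x_N<L}e^{i\sum k_jx_j}dx=\sum_{r=0}^N\ \prod_{j\le r}\frac{i}{k_j+\dots+k_r}\ \prod_{j>r}\frac{-ie^{iLk_j}}{k_{r+1}+\dots+k_j}.
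\end{equation}
The nested denominators take the place of the geometric series in \cite{Lee}, and the following identity symmetrizes them. It is formula (12) of \cite{CLD1}. Our proof follows that of Lemma 3.2 in \cite{Lee}.

\begin{lemma}\label{lee}
For $N\ge1$,
\begin{multline*}
\sum_{\sigma\in\mathbb S_N}\prod_{j<k}\Big(1-\frac{ic}{\lambda_{\sigma(k)}-\lambda_{\sigma(j)}}\Big)\prod_j\frac1{\lambda_{\sigma(j)}+\dots+\lambda_{\sigma(N)}}\\
=\prod_j\frac1{\lambda_j}\prod_{j<k}\Big(1+\frac{ic}{\lambda_j+\lambda_k}\Big).
\end{multline*}
\end{lemma}
\begin{proof}
The case $N=1$ is trivial. Group the permutations by $l=\sigma(1)$, apply the case $N-1$ to each group, and divide by the right side. It remains to prove
\begin{equation}\label{step}
\sum_l\lambda_l\prod_{k\ne l}\frac{(\lambda_l-\lambda_k+ic)(\lambda_l+\lambda_k)}{(\lambda_l-\lambda_k)(\lambda_l+\lambda_k+ic)}=\sum_k\lambda_k .
\end{equation}
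Consider
\[
g(z)=(2z+ic)\prod_k\frac{(z-\lambda_k+ic)(z+\lambda_k)}{(z-\lambda_k)(z+\lambda_k+ic)} .
\]
Its residue at $\lambda_l$ is $2ic$ times the $l$th term on the left of (\ref{step}). Since $g(-ic-z)=-g(z)$, it has the same residue at $-ic-\lambda_l$. At infinity $g(z)=2z+ic+4icz^{-1}\sum_k\lambda_k+O(z^{-2})$, so the residues add up to $4ic\sum_k\lambda_k$. This gives (\ref{step}).
\end{proof}

Now insert (\ref{nested}) into (\ref{chi}). In the $r$th term, group the permutations by the set $\sigma(\{1,\dots,r\})$. Put $\epsilon_j=1$ on this set and $\epsilon_j=-1$ on its complement. Lemma \ref{lee} sums over the orderings of the set. It also sums over the orderings of the complement, once the order is reversed and $\lambda_j$ is replaced by $-\lambda_j$. Hence, for generic $\lambda$, the integral of the right side of (\ref{chi}) over $0<x_1<\dots<x_N<L$ is
\begin{equation}\label{Omega}
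\Omega_N(\lambda;\omega):=\sum_{\epsilon\in\{\pm1\}^N}\ \prod_{j:\,\epsilon_j=-1}\omega_j\ \prod_j\frac{i}{\epsilon_j\lambda_j}\prod_{j<k}\Big(1+\frac{ic}{\epsilon_j\lambda_j+\epsilon_k\lambda_k}\Big)
\end{equation}
with $\omega_j=e^{iL\lambda_j}$. This is a continuum analogue of the bounded Littlewood identities, such as the one in \cite{Fi}.

For the moment let the $\omega_j$ be free variables, and put $\Omega_0=1$. The function $\Omega_N$ is symmetric in the pairs $(\lambda_j,\omega_j)$. It has at most simple poles, at $\lambda_j=0$ and $\lambda_j=\pm\lambda_k$. From (\ref{Omega}) we read off
\begin{align}
\Res_{\lambda_1=0}\Omega_N&=i(1-\omega_1)\prod_{k\ge2}\Big(1+\frac{ic}{\lambda_k}\Big)\,\Omega_{N-1},\label{res1}\\
\Res_{\lambda_2=-\lambda_1}\Omega_N&=\frac{ic}{\lambda_1^2}(1-\omega_1\omega_2)\prod_{k\ge3}\Big(1+\frac{ic}{\lambda_k-\lambda_1}\Big)\Big(1+\frac{ic}{\lambda_k+\lambda_1}\Big)\,\Omega_{N-2}.\label{res2}
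\end{align}
On the right the remaining $\lambda_k$ are unchanged. In (\ref{res1}) each $\omega_k$ is divided by $S(\lambda_k)$, and in (\ref{res2}) by $S(\lambda_k-\lambda_1)S(\lambda_k+\lambda_1)$.

\begin{lemma}\label{zero}
If $N\ge1$ and $\omega_j=\prod_{k\ne j}S(\lambda_j-\lambda_k)$, then $\Omega_N$ is zero as a rational function of $\lambda$.
\end{lemma}
\begin{proof}
Since $S(x)S(-x)=1$, the product of the $\omega_j$ in (\ref{Omega}) equals the product of $S(\lambda_j-\lambda_k)$ over $\epsilon_j=-1$, $\epsilon_k=1$. Its denominators cancel against the factors $1+ic/(\lambda_k-\lambda_j)$, so the substitution creates no new poles. The result is symmetric in $\lambda$, and therefore has no pole at $\lambda_j=\lambda_k$.

The modified $\omega_k$ in (\ref{res1}) and (\ref{res2}) satisfy the hypothesis for the remaining variables, so these residues vanish by induction. If no variables remain, they vanish because $\omega_1=1$ or $\omega_1\omega_2=1$. Thus $\Omega_N$ has no pole in $\lambda_1$. It tends to $0$ as $\lambda_1\to\infty$, so it is zero.
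\end{proof}

The next formula is the one conjectured in \cite{DWBC} and proved in \cite{Br}. We deduce it from (\ref{Omega}) by Korepin's recursion \cite{Ko}, which was adapted to overlaps by Jiang and Pozsgay \cite{JP} and by Chen \cite{Ch}.

\begin{lemma}\label{overlap}
We have $p_I=0$ unless $I=-I$, and in that case
\begin{equation}\label{pI}
p_I=\frac{N!}{N^N}\,\frac{\det G^+}{\det G^-}\prod_{j=1}^Mw(\mu_j),\qquad w(\lambda)=\frac{n^2c^2}{\lambda^2(\lambda^2+c^2/4)} .
\end{equation}
The ratio of the determinants lies between $e^{-2n/c}$ and $e^{2n/c}$.
\end{lemma}
\begin{proof}
We first prove a more general statement by induction on $N$, odd or even. Let $\lambda_1,\dots,\lambda_N$ be distinct nonzero reals, numbered so that the opposite pairs among them are $(\lambda_{2j-1},\lambda_{2j})=(\mu_j,-\mu_j)$, $j\le P$. Let $\omega(x)$ be analytic near the points $\pm\lambda_j$, with
\[
\omega(x)\omega(-x)=1,\qquad \omega(\lambda_j)=\prod_{k\ne j}S(\lambda_j-\lambda_k),
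\]
and put $m_j=-i\omega'(\mu_j)/\omega(\mu_j)$. By (\ref{res2}), the function $\Omega_N(\lambda';\omega(\lambda'))$ is analytic at $\lambda'=\lambda$. Let $D$ be its value there. We claim that $D=0$ if $2P<N$, and that for $2P=N$
\begin{equation}\label{D}
D=\det G^+(m)\prod_j\frac{c}{\mu_j^2}\prod_{j<k}\Big(1+\frac{c^2}{(\mu_j-\mu_k)^2}\Big)\Big(1+\frac{c^2}{(\mu_j+\mu_k)^2}\Big).
\end{equation}
Here $G^+(m)$ has $m_j$ in place of $L$ in its $j$th diagonal entry.

Take $\lambda'_{2j}=-\mu_j+\delta_j$ for $j\le P$ and keep the other variables fixed. Then $D$ is the coefficient of $\delta_1\cdots\delta_P$ in $\delta_1\cdots\delta_P\,\Omega_N$. Since $\Omega_N$ is affine in each
\[
\omega(\lambda'_{2j})=\omega(\mu_j)^{-1}\big(1+im_j\delta_j+O(\delta_j^2)\big),
\]
$D$ depends on the choice of $\omega$ only through $m$, and is affine in each $m_j$. By (\ref{res2}),
\[
\frac{\partial D}{\partial m_1}=\frac c{\mu_1^2}\prod_{k\ge3}\Big(1+\frac{ic}{\lambda_k-\mu_1}\Big)\Big(1+\frac{ic}{\lambda_k+\mu_1}\Big)\tilde D .
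\]
Here $\tilde D$ is formed from $\lambda_3,\dots,\lambda_N$ and the function $\omega(x)/(S(x-\mu_1)S(x+\mu_1))$. This function satisfies the same hypotheses, with $m_k$ replaced by $m_k+K^+_{1k}$. The same replacement turns $G^+(m)$ for the remaining pairs into the minor of $G^+(m)$ without its first row and column. So, by induction and symmetry, the two sides of the claim have the same derivative in every $m_j$.

It remains to compare them at $m=0$. The rows of $G^+(0)$ sum to zero, so $\det G^+(0)=0$. To compute $D$, take $\omega$ locally constant and approach $\lambda$ along $\lambda'_j=\lambda_j+\delta$. The differences $\lambda_j'-\lambda_k'$ do not change, so Lemma \ref{zero} gives $D=0$. The claim follows.

Now take $\omega(x)=e^{iLx}$. Then $m_j=L$ and $\langle\Psi_0,\chi_I\rangle=N!L^{-N/2}D$. If $I=-I$, no rapidity is zero, and (\ref{D}) and (\ref{norm}) give (\ref{pI}). If $I\ne-I$, we get $p_I=0$ whenever no rapidity is zero. This excludes only isolated values of $c$, because $\lambda_j\to2\pi I_j/L\ne0$ as $c\to\infty$. Those values follow by continuity.

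Finally, $G^--G^+$ has the entries $2K(\mu_j+\mu_k)=2\int e^{-c|s|}e^{is\mu_j}e^{is\mu_k}ds$, so its trace norm is at most $4M/c$. Every matrix on the segment from $G^+$ to $G^-$ is at least $L$. Hence $\log\det$ changes along it by at most $4M/(cL)=2n/c$.
\end{proof}

From now on $I$ is symmetric, and $I^+$ denotes the set of its $M$ positive elements.

\subsection{Distribution of the rapidities}
We first solve the saddle point equation. The solution was found in \cite{DWBC}, and we verify the properties that we need. With $y=4n/c$, put
\[
F(b)=\sum_{m\ge0}\frac{y^m}{m!\,b(b+1)\cdots(b+m-1)},\qquad R(b)=y\frac{\partial}{\partial y}\log F(b)=\frac{yF(b+1)}{bF(b)} .
\]
For real $\lambda\neq0$ and $b=-2i\lambda/c$ we have $w(\lambda)=y^2/|b(b+1)|^2$. Define the even functions
\[
a=w\,|F(b+2)|^2,\qquad \ell=\log(1+a),\qquad\vartheta=\frac a{1+a},\qquad\rho=\frac1{2\pi}\re R(b).
\]
This agrees with (\ref{rho}), because $F(b)=\Gamma(b)y^{(1-b)/2}\,\mathsf I_{b-1}(2\sqrt y)$.

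\begin{lemma}\label{tba}
The functions $\log(a/w)$ and $\lambda a'/a$ are bounded, and
\begin{gather}
\log a=\log w+\frac1{2\pi}K*\ell,\qquad \rho=\frac{\vartheta}{2\pi}(1+K*\rho),\label{tba1}\\
\int_{\mathbb R}\ell\,d\lambda=4\pi n,\qquad\int_{\mathbb R}\rho\,d\lambda=n.\label{tba2}
\end{gather}
\end{lemma}
\begin{proof}
Comparing coefficients gives $F(b)=F(b+1)+\frac{y}{b(b+1)}F(b+2)$, that is,
\begin{equation}\label{cf}
y/R(b)=b+R(b+1).
\end{equation}
Also $F(b)=1+y/b+O(|b|^{-2})$ as $b\to\infty$ in $\re b\ge0$. So for fixed $b$ in this half-plane and large $m$, $R(b+m)$ has positive real part. Descending by (\ref{cf}), we see that $R$ is analytic with positive real part on $\re b\ge0$. Since $F(b)=yF(b+1)/(bR(b))$, the function $F$ has no zero there, and its only singularity there is a simple pole at $0$. With Cauchy's estimate for $F'$ this proves the two bounds.

Let $b$ be imaginary. The real parts of (\ref{cf}) at $b$ and at $b+1$ give
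\begin{equation}\label{ReR}
\re R(b)=\frac{|R(b)R(b+1)|^2}{y^2}\big(1+\re R(b+2)\big)=\frac{a\,\big(1+\re R(b+2)\big)}{|F(b)|^2}.
\end{equation}
This says that $|F(b)|^2$ and $a$ have the same derivative in $y$ at fixed $b$. Letting $y\to0$ we obtain $|F(b)|^2=1+a$.

The functions $\re R$ and $\log|F|^2-\log|1+1/b|^2$ are bounded and harmonic in the right half-plane, and continuous up to its boundary. The function $\log|1+1/b|^2$ is the Poisson integral of its boundary values. Hence $\log|F|^2$ and $\re R$ are the Poisson integrals of $\ell$ and $2\pi\rho$. In the variable $\lambda$, the Poisson kernel for the line $\re b=2$ is $K/2\pi$. Therefore $\log|F(b+2)|^2=K*\ell/2\pi$ and $\re R(b+2)=K*\rho$, and (\ref{tba1}) follows from (\ref{ReR}).

As $b\to+\infty$, the Poisson integral of an integrable $f\geq0$ is asymptotic to $\frac2{\pi cb}\int f\,d\lambda$. Comparing with $\log|F|^2\sim2y/b$ and $R\sim y/b$ gives (\ref{tba2}).
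\end{proof}

In particular $\vartheta$ and $\rho$ are $O(\lambda^{-4})$. Next we rewrite $p_I$ by means of the counting function
\[
z_I(\lambda)=\lambda+\int\Theta(\lambda-\mu)\,\nu_I(d\mu).
\]
It is odd, and $z_I'=1+K*\nu_I$ lies between $1$ and $1+2n/c$. By (\ref{bethe}), the $\mu_j$ are the points $z_I^{-1}(2\pi J/L)$ with $J\in I^+$.

Call a positive $C^1$ function $u$ on $(0,\infty)$ \textit{admissible} if $u/w$ and $\lambda u'/u$ are bounded. For such $u$ put $\ell_u=\log(1+u)$ and
\[
W_u(I)=\prod_{j=1}^Mu(\mu_j)\ \exp\Big(-\frac L{2\pi}\int_0^\infty\ell_u\,z_I'\,d\lambda\Big).
\]
By (\ref{tba1}) and (\ref{tba2}),
\[
\sum_{j=1}^M\log\frac{a(\mu_j)}{w(\mu_j)}=\frac L{2\pi}\int_0^\infty\ell\,(z_I'-1)\,d\lambda=\frac L{2\pi}\int_0^\infty\ell\,z_I'\,d\lambda-N .
\]
Thus $W_a(I)=e^{-N}\prod_jw(\mu_j)$. Lemma \ref{overlap} and Stirling's formula now give
\begin{equation}\label{pW}
C^{-1}\sqrt N\,W_a(I)\le p_I\le C\sqrt N\,W_a(I).
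\end{equation}

Let $\mathcal Z$ be the set of the functions $z_I$ for all $N$ and $I$. For $z\in\mathcal Z$ and $J=\frac12,\frac32,\dots$ put $\xi_J=z^{-1}(2\pi J/L)$. Let $P_{u,z}$ be the law of the random set which contains each $J$ independently with probability $u(\xi_J)/(1+u(\xi_J))$, so that
\[
P_{u,z}(I^+)=\prod_{J\in I^+}u(\xi_J)\ \exp\Big(-\sum_J\ell_u(\xi_J)\Big).
\]
Free fermions also serve as the reference system in \cite{DLP}. Because of (\ref{pW}), we only need an upper bound.

\begin{lemma}\label{dom}
Let $u$ be admissible. Then $W_u(I)\le L^CP_{u,z_I}(I^+)$ for large $N$. For each $\eta>0$ there is a finite set $\mathcal Z_\eta\subset\mathcal Z$ such that, for large $N$ and all $I$,
\[
W_u(I)\le e^{\eta L}\sum_{z\in\mathcal Z_\eta}P_{u,z}(I^+).
\]
In particular $\sum_IW_u(I)\le e^{o(L)}$.
\end{lemma}
\begin{proof}
Admissibility gives $\lambda|\ell_u'|\le C\min(1,\lambda^{-4})$. Compare $\ell_u(\xi_J)$ with the integral of $\ell_u(z^{-1}(2\pi s/L))$ over $J\le s\le J+1$. The total error is at most the variation of $\ell_u$ on $[\xi_{1/2},\infty)$, and $\xi_{1/2}\ge1/(CL)$. So, uniformly in $z\in\mathcal Z$,
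\begin{equation}\label{riemann}
\sum_J\ell_u(\xi_J)\le\frac L{2\pi}\int_0^\infty\ell_u\,z'\,d\lambda+C\log L .
\end{equation}
Taking $z=z_I$ proves the first assertion.

The functions $z(\lambda)/\lambda$, $z\in\mathcal Z$, are uniformly bounded and uniformly Lipschitz, and they differ from $1$ by at most $\pi n/\lambda$. Hence for $0<\delta<\frac12$ there is a finite subset of $\mathcal Z$ in which, for every $N$ and $I$, some $z$ satisfies $|z-z_I|\le\delta\lambda$ on $(0,\infty)$. Take this $z$. If $J\in I^+$ corresponds to $\mu_j$, then
\[
|\xi_J-\mu_j|\le|z(\xi_J)-z(\mu_j)|=|z_I(\mu_j)-z(\mu_j)|\le\delta\mu_j ,
\]
so $u(\mu_j)\le e^{C\delta}u(\xi_J)$. Integration by parts gives
\[
\Big|\int_0^\infty\ell_u\,(z_I'-z')\,d\lambda\Big|\le\delta\int_0^\infty\lambda|\ell_u'|\,d\lambda\le C\delta .
\]
With (\ref{riemann}) we get $W_u(I)\le L^Ce^{C\delta L}P_{u,z}(I^+)$. Now choose $\delta$ small.
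\end{proof}

We can now state the first result.

\begin{theorem}\label{T1}
Let $c,n>0$. For every bounded continuous $f$ and every $\varepsilon>0$ there is $\kappa>0$ such that, for large $N$,
\[
\mathbb P\Big(\Big|\frac1L\sum_{j=1}^Nf(\lambda_j)-\int_{\mathbb R}f\rho\,d\lambda\Big|>\varepsilon\Big)\le e^{-\kappa L}.
\]
\end{theorem}
\begin{proof}
Both $\nu_I$ and $\rho\,d\lambda$ are even and have mass $n$. So it suffices to treat even smooth $f$ of compact support. Put $X_I=\int f\,d\nu_I-\int f\rho\,d\lambda$.

The operator $Th=\frac1{2\pi}K*(\vartheta h)$ is a strict contraction in the supremum norm, because $K*\vartheta/2\pi$ is continuous, less than $1$, and zero at infinity. Let $h=(1-T)^{-1}f$. It is even, bounded and $C^1$. Also $\lambda h'$ is bounded, since $|\lambda K'(\lambda-\mu)|\le C(1+|\mu|)$ and $\vartheta(\mu)=O(\mu^{-4})$. By (\ref{tba1}), $\int f\rho=\frac1{2\pi}\int\vartheta h$. Therefore
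\begin{equation}\label{X}
X_I=\int h\,d\nu_I-\frac1{2\pi}\int_{\mathbb R}\vartheta h\,z_I'\,d\lambda .
\end{equation}

The function $u=ae^{sh}$ is admissible. If $|s|\sup|h|\le1$, then
\[
\ell_u-\ell=\log\big(1+\vartheta(e^{sh}-1)\big)\le\vartheta\,(sh+s^2h^2).
\]
By (\ref{X}) this gives $W_u(I)\ge W_a(I)\exp(\frac12sLX_I-Cs^2L)$, with $C$ independent of $s$. So (\ref{pW}) and Lemma \ref{dom} yield
\[
\mathbb E\,e^{sLX_I/2}\le e^{Cs^2L+o(L)} .
\]
Markov's inequality, with $s$ small and of either sign, finishes the proof.
\end{proof}

By (\ref{tba1}), $\rho(\lambda)\sim n^2c^2/(2\pi\lambda^4)$ at infinity. The thermal densities of \cite{YY} have Gaussian tails, so $\rho$ is not one of them.

The theorem also confirms the prediction (see \cite{AC}) that the entropy of the law $p$ is half of the Yang--Yang entropy
\[
s_{\rm YY}=-\int_{\mathbb R}\frac\rho\vartheta\big(\vartheta\log\vartheta+(1-\vartheta)\log(1-\vartheta)\big)d\lambda .
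\]

\begin{corollary}
As $N\to\infty$, $-L^{-1}\sum_Ip_I\log p_I\to\frac12s_{\rm YY}$.
\end{corollary}
\begin{proof}
By (\ref{pI}), $-L^{-1}\log p_I=n-\frac12\int\log w\,d\nu_I+o(1)$ uniformly in $I$. Theorem \ref{T1} applies to $\log w$ truncated at a large level. The expected truncation error is uniformly small. Near $0$ this follows from $\mu_j\ge j/(CL)$, and near infinity from $\mathbb E\int\lambda^2d\nu_I\le cn^2$, which is (\ref{energy}). So the limit is $n-\frac12\int\rho\log w$. On the other hand, (\ref{tba1}) and (\ref{tba2}) give
\[
s_{\rm YY}=\int\Big(\frac{1+K*\rho}{2\pi}\,\ell-\rho\log a\Big)d\lambda=2n-\int\rho\log w\,d\lambda .\qedhere
\]
\end{proof}

\subsection{The pair correlation}
Consider the linear equation
\begin{equation}\label{phi}
\phi(\lambda)=\int_{\mathbb R}K(\lambda-\mu)\big(\lambda-\mu-\phi(\lambda)+\phi(\mu)\big)\rho(\mu)\,d\mu .
\end{equation}
The function $xK(x)$ is bounded. After solving for $\phi(\lambda)$, the equation becomes a contraction in the supremum norm, with constant $\sup\frac{K*\rho}{1+K*\rho}<1$. So it has a unique bounded continuous solution. Define
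\begin{equation}\label{gstar}
g_2^*=\frac2{cn^2}\int_{\mathbb R}\lambda\,\phi(\lambda)\rho(\lambda)\,d\lambda .
\end{equation}
This is the value that the Hellmann--Feynman formula assigns to the density $\rho$, which is the prescription used in \cite{DWBC}.

\begin{theorem}\label{T2}
For all $c,n>0$, $\ \lim_{N\to\infty}\overline{g_2}=g_2^*$.
\end{theorem}
\begin{proof}
We begin with fixed $N$ and $L$. By (\ref{chi}), $c\mapsto\chi_I$ is differentiable with values in $H^1$. Differentiate $\mathcal E(\Phi,\chi_I)=E_I\langle\Phi,\chi_I\rangle$ in $c$, and then put $\Phi=\chi_{I'}$. This gives
\[
q(\chi_{I'},\chi_I)=\partial_cE_I\,\langle\chi_{I'},\chi_I\rangle+(E_I-E_{I'})\langle\chi_{I'},\partial_c\chi_I\rangle .
\]
Hence $q$ is diagonal on each eigenspace of $H$, even a degenerate one. The expansion of $\Psi_t$ in the $\chi_I$ converges in the form norm uniformly in $t$. So $g_2$ is a uniform limit of trigonometric polynomials, and
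\begin{equation}\label{avg}
\overline{g_2}=\mathbb E\,\frac{\partial_cE_I}{n^2L}.
\end{equation}

Regard $\mathcal L=G/L-1\ge0$ as an operator on $L^2(\nu_I)$. Since $\partial_c\Theta(x)=-xK(x)/c$, differentiating (\ref{bethe}) gives $c(1+\mathcal L)\partial_c\lambda=\mathcal L\lambda$. Thus
\[
\frac{\partial_cE_I}{L}=\frac2c\,Y_I,\qquad Y_I=\langle\lambda,\mathcal L(1+\mathcal L)^{-1}\lambda\rangle_{\nu_I}.
\]
We have $0\le Y_I\le\langle\lambda,\mathcal L\lambda\rangle_{\nu_I}\le cn^2$, because $x^2K(x)\le2c$. By (\ref{avg}) and Theorem \ref{T1}, it is therefore enough to show that $Y_I\to\int\lambda\phi\rho$ whenever $\nu_I\to\rho\,d\lambda$ weakly.

For a finite measure $\nu$ put
\begin{align*}
\mathcal J(\nu)&=\int\phi^2d\nu+\frac12\iint K(\lambda-\mu)\big(\lambda-\mu-\phi(\lambda)+\phi(\mu)\big)^2\nu(d\lambda)\nu(d\mu),\\
r_\nu(\lambda)&=\phi(\lambda)-\int K(\lambda-\mu)\big(\lambda-\mu-\phi(\lambda)+\phi(\mu)\big)\nu(d\mu).
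\end{align*}
For $\nu=\nu_I$ these are $\langle\phi,\phi\rangle+\langle\lambda-\phi,\mathcal L(\lambda-\phi)\rangle$ and $r=(1+\mathcal L)\phi-\mathcal L\lambda$. Completing the square,
\[
0\le\mathcal J(\nu_I)-Y_I=\langle r,(1+\mathcal L)^{-1}r\rangle_{\nu_I}\le\int r_{\nu_I}^2\,d\nu_I .
\]
Both $\mathcal J(\nu)$ and $\int r_\nu^2\,d\nu$ are sums of integrals of bounded continuous functions against powers of $\nu$, so they are weakly continuous. By (\ref{phi}), $r_\rho=0$. Hence $Y_I\to\mathcal J(\rho)$. Multiplying (\ref{phi}) by $(\lambda-\phi)\rho$ and integrating shows that $\mathcal J(\rho)=\int\lambda\phi\rho$.
\end{proof}

\subsection{Relaxation for generic coupling}
To control the fluctuations in time we must exclude resonances between the energies. For free fermions, Shiraishi and Tasaki \cite{ST} proved nondegeneracy of the spectrum by number theory. Here we use the interaction.

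\begin{lemma}\label{indep}
There is a countable set $\mathcal N$ with the following property. If $c/n\notin\mathcal N$, then for every even $N$ the energies $E_I$, $I=-I$, are linearly independent over $\mathbb Q$.
\end{lemma}
\begin{proof}
Fix $N$, and put $v=2\pi n/(cN)$ and $x_j=L\lambda_j/2\pi$. Then (\ref{bethe}) is the case $\varepsilon=1/\pi$ of
\begin{equation}\label{xeq}
x_j=I_j-\varepsilon\sum_kA(x_j-x_k),\qquad A(x)=\arctan(vx).
\end{equation}
For each $\varepsilon$ this has an analytic solution near $v=0$. By iteration, its Taylor coefficients in $v$ lie in $\mathbb Q[\varepsilon]$. Put $e_I(v,\varepsilon)=\sum_jx_j^2$, so that $E_I=(2\pi/L)^2e_I(v,1/\pi)$.

There are only countably many possible rational relations. Suppose that a nontrivial one, $\sum_Ir_Ie_I(v,1/\pi)=0$, holds for uncountably many $v>0$. By analyticity it holds for all $v>0$. Each Taylor coefficient in $v$ is then a rational polynomial in $\varepsilon$ which vanishes at $1/\pi$. As $\pi$ is transcendental,
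\begin{equation}\label{rel}
\sum_Ir_Ie_I(v,\varepsilon)=0\quad\text{identically near }(0,0).
\end{equation}

We now expand in $\varepsilon$ instead. Write $\alpha_d=A(d)=-\alpha_{-d}$ for integers $d$. The functions $\alpha_1,\alpha_2,\dots$ of $v$ are algebraically independent over $\mathbb C(v)$. Indeed, continuation around $v=i/d$ changes $\alpha_d$ by $\pm\pi$ and fixes the others, and a polynomial which vanishes on a translate of $\pi\mathbb Z^m$ is zero. For $s\ge1$ and $d\ne0$ the derivative $A^{(s)}(d)$ is rational in $v$. Its only finite poles are at $v=\pm i/d$, and they have order exactly $s$.

Put $d_{jk}=I_j-I_k$, $\beta_j=\sum_k\alpha_{d_{jk}}$, $\beta_{jk}=\beta_j-\beta_k$ and $\delta_j=x_j-I_j$. Then (\ref{xeq}) reads
\[
\delta_j=-\varepsilon\beta_j-\varepsilon\sum_{k\neq j}\sum_{s\ge1}\frac{A^{(s)}(d_{jk})}{s!}(\delta_j-\delta_k)^s .
\]
So $\delta_j$ is a power series in $\varepsilon$ with coefficients in $\mathbb C(v)[\alpha_1,\alpha_2,\dots]$. Define the \textit{defect} of a monomial as its degree in $\varepsilon$ minus its degree in the $\alpha_d$. No monomial of $\delta_j$ has negative defect, and the part of defect $0$ is $-\varepsilon\beta_j$. The part of defect $1$ is $-\varepsilon\sum_{k\ne j}B_{jk}$, where
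\[
B_{jk}=\sum_{s\ge1}\frac{A^{(s)}(d_{jk})}{s!}(-\varepsilon\beta_{jk})^s=-B_{kj}.
\]
Hence the part of $e_I$ of defect $1$ is $-2\varepsilon\sum_{j>k}(d_{jk}-\varepsilon\beta_{jk})B_{jk}$. For $s\ge2$ its coefficient of $\varepsilon^{s+1}$ is
\begin{equation}\label{coef}
-\frac2{s!}\sum_{j>k}(-\beta_{jk})^s\Big(d_{jk}A^{(s)}(d_{jk})+sA^{(s-1)}(d_{jk})\Big).
\end{equation}
By (\ref{rel}) and algebraic independence, the expressions (\ref{coef}) satisfy the relation with coefficients $r_I$, as polynomials in the $\alpha_d$.

Let $d$ be the largest diameter $I_N-I_1$ among the sets with $r_I\ne0$, and take the coefficient of the pole of order $s$ at $v=i/d$. Only the sets of diameter $d$ contribute, and only through $(j,k)=(N,1)$. Since $I=-I$, we have $\beta_{N1}=2\beta_N$ and $I_N=d/2$. Therefore
\[
\sum_{I:\ I_N=d/2}r_I\Big(\sum_{k<N}\alpha_{d/2-I_k}\Big)^s=0\qquad\text{for all }s\ge2 .
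\]
The linear forms in the parentheses are nonzero, and different sets $I$ give different forms. By the Vandermonde determinant all these $r_I$ vanish, which contradicts the choice of $d$.
\end{proof}

This brings us to the last result.

\begin{theorem}\label{T3}
Suppose that $c/n\notin\mathcal N$. There is $\kappa>0$ such that, for large $N$ and every bounded operator $B$,
\begin{equation}\label{var}
\overline{\Big|\langle\Psi_t,B\Psi_t\rangle-\sum_Ip_IB_{II}\Big|^2}\le e^{-\kappa L}\|B\|^2,
\end{equation}
where $B_{II'}$ are the matrix elements in the normalized basis $\chi_I/\|\chi_I\|$. Moreover,
\[
\lim_{N\to\infty}\overline{|g_2-g_2^*|^2}=0 .
\]
In particular, for each $\varepsilon>0$ the upper density of the times at which $|g_2(t)-g_2^*|>\varepsilon$ tends to $0$ as $N\to\infty$.
\end{theorem}
\begin{proof}
For any $z\in\mathcal Z$, at least $L/2\pi-1$ of the points $\xi_J$ lie in $[1,2]$. There $\vartheta$ is bounded away from $0$ and $1$. So $P_{a,z}$ gives exponentially small mass to each set. By (\ref{pW}) and the first part of Lemma \ref{dom}, $\max_Ip_I\le e^{-\kappa L}$ for some $\kappa>0$.

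By Lemma \ref{indep} the differences $E_I-E_{I'}$, $I\ne I'$, are nonzero and distinct. As in Tasaki \cite{Ta} and Reimann \cite{Re}, the left side of (\ref{var}) then equals
\[
\sum_{I\ne I'}p_Ip_{I'}|B_{II'}|^2\le\|B\|^2\max_Ip_I .
\]
This proves (\ref{var}).

The form $q$ is unbounded, so for $g_2$ we need a tail estimate. By H\"older's inequality and $z_I(\mu)\ge\mu$,
\[
E_I^{5/4}\le CN^{1/4}\sum_{J\in I^+}(2\pi J/L)^{5/2}.
\]
Under any $P_{a,z}$ the last sum has mean $\sum_J\vartheta(\xi_J)(2\pi J/L)^{5/2}\le CL$, because $\xi_J\ge J/(CL)$ and $\vartheta=O(\lambda^{-4})$. So (\ref{pW}) and Lemma \ref{dom} give $\mathbb E\,E_I^{5/4}\le e^{o(L)}$.

Let $\Pi$ be the spectral projection of $H$ onto $[0,\Lambda]$, with $\Lambda=e^{\kappa L/4}$. Then
\[
\mathcal E(\Psi_t-\Pi\Psi_t)=\sum_{E_I>\Lambda}p_IE_I\le\Lambda^{-1/4}e^{o(L)} .
\]
By (\ref{energy}),
\[
|q(\Psi_t)-q(\Pi\Psi_t)|\le\frac2c\,\mathcal E(\Psi_0)^{1/2}\,\mathcal E(\Psi_t-\Pi\Psi_t)^{1/2},
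\]
which is exponentially small, uniformly in $t$. The form $q(\Pi\,\cdot\,)$ is given by an operator of norm at most $\Lambda/c$. By (\ref{var}), its variance in time is at most $c^{-2}e^{-\kappa L/2}$. Hence $\overline{|g_2-\overline{g_2}|^2}$ is exponentially small, and Theorem \ref{T2} completes the proof.
\end{proof}

\begin{remark}
The theorems give no bound on the relaxation time, and the opposite order of limits, $N\to\infty$ before $t\to\infty$, is not treated. Although (\ref{var}) holds for every bounded observable, the only local observable whose limiting value we have identified is $g_2$. For the XXZ chain the analogue of the condensate is the N\'eel state, which is the alternating initial condition of \cite{Lee}. The rapidities of that chain are complex, so Lemma \ref{dom} does not carry over as it stands.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AC} V. Alba and P. Calabrese, Quench action and R\'enyi entropies in integrable systems, Phys. Rev. B 96 (2017), 115421.
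\bibitem{Br} M. Brockmann, Overlaps of $q$-raised N\'eel states with XXZ Bethe states and their relation to the Lieb--Liniger Bose gas, J. Stat. Mech. (2014), P05006.
\bibitem{CLD1} P. Calabrese and P. Le Doussal, An exact solution for the KPZ equation with flat initial conditions, Phys. Rev. Lett. 106 (2011), 250603; arXiv:1104.1993.
\bibitem{CLD2} P. Calabrese and P. Le Doussal, Interaction quench in a Lieb--Liniger model and the KPZ equation with flat initial conditions, J. Stat. Mech. (2014), P05004.
\bibitem{CE} J.-S. Caux and F. H. L. Essler, Time evolution of local observables after quenching to an integrable model, Phys. Rev. Lett. 110 (2013), 257203.
\bibitem{Ch} H.-H. Chen, Exact overlaps in the Lieb--Liniger model from coordinate Bethe ansatz, Phys. Lett. B 808 (2020), 135631.
\bibitem{CDEO} M. Cramer, C. M. Dawson, J. Eisert and T. J. Osborne, Exact relaxation in a class of nonequilibrium quantum lattice systems, Phys. Rev. Lett. 100 (2008), 030602.
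\bibitem{DWBC} J. De Nardis, B. Wouters, M. Brockmann and J.-S. Caux, Solution for an interaction quench in the Lieb--Liniger Bose gas, Phys. Rev. A 89 (2014), 033601.
\bibitem{Do} T. C. Dorlas, Orthogonality and completeness of the Bethe Ansatz eigenstates of the nonlinear Schroedinger model, Comm. Math. Phys. 154 (1993), 347--376.
\bibitem{DLP} T. C. Dorlas, J. T. Lewis and J. V. Pul\'e, The Yang--Yang thermodynamic formalism and large deviations, Comm. Math. Phys. 124 (1989), 365--402.
\bibitem{Fi} I. Fischer, Bounded Littlewood identity related to alternating sign matrices, arXiv:2301.00175.
\bibitem{GEF} M. Gluza, J. Eisert and T. Farrelly, Equilibration towards generalized Gibbs ensembles in non-interacting theories, SciPost Phys. 7 (2019), 038.
\bibitem{JP} Y. Jiang and B. Pozsgay, On exact overlaps in integrable spin chains, J. High Energy Phys. 06 (2020), 022.
\bibitem{KBP} K. Klobas, B. Bertini and L. Piroli, Exact thermalization dynamics in the ``Rule 54'' quantum cellular automaton, Phys. Rev. Lett. 126 (2021), 160602.
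\bibitem{Ko} V. E. Korepin, Calculation of norms of Bethe wave functions, Comm. Math. Phys. 86 (1982), 391--418.
\bibitem{KCC} M. Kormos, M. Collura and P. Calabrese, Analytic results for a quantum quench from free to hard-core one-dimensional bosons, Phys. Rev. A 89 (2014), 013609.
\bibitem{KSCCI} M. Kormos, A. Shashi, Y.-Z. Chou, J.-S. Caux and A. Imambekov, Interaction quenches in the one-dimensional Bose gas, Phys. Rev. B 88 (2013), 205131.
\bibitem{Lee} E. Lee, Distribution of a particle's position in the ASEP with the alternating initial condition, J. Stat. Phys. 140 (2010), 635--647.
\bibitem{LL} E. H. Lieb and W. Liniger, Exact analysis of an interacting Bose gas. I, Phys. Rev. 130 (1963), 1605--1616.
\bibitem{OQR} J. Ortmann, J. Quastel and D. Remenik, Exact formulas for random growth with half-flat initial data, Ann. Appl. Probab. 26 (2016), 507--548.
\bibitem{Re} P. Reimann, Foundation of statistical mechanics under experimentally realistic conditions, Phys. Rev. Lett. 101 (2008), 190403.
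\bibitem{RDYO} M. Rigol, V. Dunjko, V. Yurovsky and M. Olshanii, Relaxation in a completely integrable many-body quantum system, Phys. Rev. Lett. 98 (2007), 050405.
\bibitem{ST} N. Shiraishi and H. Tasaki, Nature abhors a vacuum: a simple rigorous example of thermalization in an isolated macroscopic quantum system, J. Stat. Phys. 191 (2024), 82.
\bibitem{Ta} H. Tasaki, From quantum dynamics to the canonical distribution: general picture and a rigorous example, Phys. Rev. Lett. 80 (1998), 1373--1376.
\bibitem{YY} C. N. Yang and C. P. Yang, Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction, J. Math. Phys. 10 (1969), 1115--1122.
\bibitem{Zill} J. C. Zill, T. M. Wright, K. V. Kheruntsyan, T. Gasenzer and M. J. Davis, Relaxation dynamics of the Lieb--Liniger gas following an interaction quench: a coordinate Bethe-ansatz analysis, Phys. Rev. A 91 (2015), 023611.
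\end{thebibliography}
\end{document}
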